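\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}\renewcommand{\H}{\mathbb H}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}

\title{Cycles attached to poles of modular forms and the arithmetic Hodge index conjecture}
\author{Claude}
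\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A pole of a meromorphic modular form of weight $2k$ determines an elliptic curve $E$, and with it a homologically trivial cycle of codimension $2k-1$. For every $E$ over $\overline\Q$, we show that the Beilinson--Bloch height of this cycle is a sum of Mahler measures of $j(E)$, taken with respect to the masses of the Hecke eigenforms of weight $2k$. We prove that each of these Mahler measures is positive. Beilinson's Hodge index inequality follows for the Hecke module generated by the cycle, with no exceptional curve or weight. It also follows for the cycles of an entire isogeny class with maximal Galois image.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $k\geq2$ and $\Gamma:=\mathrm{SL}_2(\Z)$. Bringmann, Jenkins, and Kane \cite{BJK} used differential operators on polar harmonic Maass forms to split the meromorphic cusp forms of weight $2k$ with a pole at $\mathfrak z\in\H$ into three subspaces. One of these, denoted $\mathbb E_{2k}^{\mathfrak z}$, has dimension $2k-1$ and plays the role of the Eisenstein series. Its elements are differentials of the third kind, with residues in $\Sym^{2k-2}H^1$ of the elliptic curve at $\mathfrak z$. Their single-valued primitives are built from Fay's resolvent kernels \cite{Fa,BF}, and their regularized inner products include the values of higher Green's functions \cite{BKvP}.

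When the poles are algebraic, such values are the archimedean terms of the height pairing of Beilinson \cite{Be} and Bloch \cite{Bl}. The basic question about this pairing is its sign. Beilinson's \emph{Hodge index conjecture} predicts that it is positive on primitive cycles. For divisors on a curve this is the theorem of Faltings and Hriljac. For cycles that do not come from abelian varieties much less is known. Gao and Zhang \cite{GaZ} proved generic positivity for Gross--Schoen and Ceresa cycles. At CM points, Zhang \cite{Zh} and Lilienfeldt and Shnidman \cite{LS} extended the formula of Gross and Zagier \cite{GZ2} to higher weight, and Du \cite{Du} recently proved modularity of Heegner cycles in the Chow group. These results leave the sign of the height undetermined. Here we compute the height attached to an arbitrary algebraic pole, with or without complex multiplication, and we prove that it is positive.

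Let $E$ be an elliptic curve over a number field $F$, and let $\cO$ be the set of finite cyclic subgroups of $E(\overline F)$. The Hecke algebra $\T:=\R[T_\ell:\ell\text{ prime}]$ acts on $\R[\cO]$. For $C\in\cO$, the graph of $E\to E/C$ defines a homologically trivial cycle $Z(C)$ of codimension $2k-1$ on $W\times E^{2k-2}$, where $W$ is a Kuga--Sato variety. In the CM case these are the generalized Heegner cycles of \cite{BDP}. For $D,D'\in\R[\cO]$ we write $\langle D,D'\rangle$ for the height pairing of $Z(D)$ and $Z(D')$, with the sign for which it should be positive. Precise definitions are in Section \ref{sec:prelim}. The trivial subgroup is denoted by $[E]$.

Throughout, $f=\sum a_f(n)q^n$ runs over the normalized Hecke eigenforms in $S_{2k}(\Gamma)$. Define a character of $\T$ by $\lambda_f(T_n):=n^{1-k}a_f(n)$, and a probability measure on $\Gamma\backslash\H$ by
\[
d\mu_f:=\frac{y^{2k}|f(z)|^2}{\|f\|^2}\frac{dx\,dy}{y^2}.
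\]
If $P\in\Z[X]$ is the primitive minimal polynomial of $a\in\overline\Q$, then the \emph{Mahler measure of $a$ with respect to a measure $\mu$} is
\[
m(\mu,a):=\frac1{\deg P}\int_{\Gamma\backslash\H}\log|P(j(w))|\,d\mu(w).
\]

\begin{theorem}\label{thm:formula}
For every elliptic curve $E$ over $\overline\Q$ and every $T\in\T$, we have
\[
\big\langle[E],T[E]\big\rangle=2\sum_f\lambda_f(T)\,m\big(\mu_f,j(E)\big).
\]
\end{theorem}

The Hodge index conjecture thus predicts that $\int\log|P(j)|\,d\mu_f\geq0$ for every nonzero $P\in\Z[X]$. This is a statement about how strongly the mass of an eigenform can concentrate. We prove it with an absolute lower bound. Let $h$ be the absolute logarithmic Weil height.

\begin{theorem}\label{thm:positive}
For every $k\geq 2$, every elliptic curve $E$ over $\overline\Q$, and every $T\in\T$, we have
\[
\big\langle T[E],T[E]\big\rangle\geq\frac{1+h(j(E))}{80}\sum_f\lambda_f(T)^2 .
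\]
\end{theorem}

\begin{remark}
In particular, the Hecke translates of $Z([E])$ always span a space of dimension at least $\dim S_{2k}(\Gamma)$ in the Chow group. Moreover, the height of each eigencomponent has the Northcott property as a function of $j(E)$.
\end{remark}

We next let the pole vary in an isogeny class. For a set $S$ of primes, let $\cO_S\subseteq\cO$ consist of the subgroups whose order has all its prime factors in $S$. Let $\T_S:=\R[T_\ell:\ell\in S]$, and let $I_S\subseteq\T_S$ be the annihilator of $S_{2k}(\Gamma)$.

\begin{theorem}\label{thm:class}
Suppose that the Tate modules of $E$ give a surjection $\mathrm{Gal}(\overline F/F)\to\prod_{\ell\in S}\mathrm{PGL}_2(\Z_\ell)$.
\begin{enumerate}
\item The height pairing is positive semidefinite on $\R[\cO_S]$, and its radical is exactly $I_S\R[\cO_S]$.
\item If $S$ contains all but finitely many primes and $n$ is a product of primes in $S$, then the group of homologically trivial classes in $\mathrm{CH}^{2k-1}(W\times E^{2k-2})$ over $F(E[n])$ has rank at least
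\[
\dim S_{2k}(\Gamma)\cdot n\prod_{\ell\mid n}\left(1+\frac1\ell\right).
\]
\end{enumerate}
\end{theorem}

\begin{remarks}\
\begin{enumerate}
\item For every $E$ without CM, the hypothesis holds with $S$ the complement of a finite set \cite{Se}. For almost all $E$ over $\Q$ one may take all odd primes \cite{Jo}. If $F\neq\Q$ and $F\cap\Q^{\mathrm{ab}}=\Q$, then for almost all $E$ over $F$ one may take all primes \cite{Zy}. The theorem then covers the entire isogeny class.
\item If $E$ has CM, then $Z([E])$ splits further under $\End(E)$. We do not prove positivity for the individual pieces, which include the classical Heegner cycles. In particular, we do not determine the sign of an individual central derivative.
\end{enumerate}
\end{remarks}

Section \ref{sec:prelim} defines the cycles and their local pairings and recalls the archimedean theory. Section \ref{sec:finite} treats the finite places, and Section \ref{sec:formula} proves Theorem \ref{thm:formula}. In Section \ref{sec:class} we extend the formula to isogeny classes. Section \ref{sec:positive} shows that the relevant logarithmic potentials are everywhere positive, which gives Theorems \ref{thm:positive} and \ref{thm:class}.

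\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions}
Set $\kappa:=2k-2$. For an elliptic curve $E'$, let $M_{E'}:=\Sym^\kappa H_1(E')(1-k)$, in the Hodge or the $\ell$-adic realization. It has weight $0$ and rank $2k-1$. These spaces form a local system $\cM$ on the moduli stack $\cY$ of elliptic curves. An isogeny $\psi$ induces the isometry $\iota(\psi):=\deg(\psi)^{1-k}\Sym^\kappa\psi_*$. For an endomorphism $\psi$ of degree $n$ and trace $2\sqrt n\cos\theta$, we put
\[
\chi(\psi):=\tr\iota(\psi)=\frac{\sin((2k-1)\theta)}{\sin\theta}\in\Q.
\]

Let $W\to X(3)$ be the smooth Kuga--Sato variety over $\Q$ of dimension $\kappa+1$. A finite group acts on $W\times E^\kappa$, by $3$-torsion translations on $W$ and by sign changes and permutations on each of the two factors. Let $\varepsilon$ be the projector for its sign character \cite{Sc,BDP}. We regard $A\in\cO$ as an isogeny $\psi_A:E\to E_A$ and write $\iota_A:=\iota(\psi_A)$. Each of the $24$ level $3$ structures on $E_A$, taken up to sign, embeds the graph of $\psi_A^\kappa$ in a fiber of $W\times E^\kappa$. The cycle $Z(A)$ is obtained by applying $\deg(\psi_A)^{1-k}\varepsilon$ to the sum of these graphs. The class of each summand in its fiber is $\iota_A$. Two such classes $\iota,\iota'$ in one fiber have intersection number $\tr(\iota'^{-1}\iota)$.

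The cycle $Z(A)$ is primitive for every ample class which is invariant under the finite group. Indeed, such a class restricts on the graph to a combination of the coordinate divisors, and $\varepsilon$ annihilates each of them.

Let $\cX$ be the compactification of $\cY$, and let $\cH$ be the direct image on $\cX$ of $\mathrm{Hom}(M_E,\cM)$. The cohomology of these stacks is the invariant cohomology of any fine modular cover. By \cite{Sc}, the $\mathrm{GL}_2(\Z/3\Z)$-invariant $\varepsilon$-part of the cohomology of $W\times E^\kappa$ is, up to shift and twist, the cohomology of $(\cX,\cH)$. The same is true after removing smooth fibers. The geometric cohomology of $(\cX,\cH)$ is concentrated in degree one, so $Z(A)$ is homologically trivial.

We recall Beilinson's local linking numbers \cite{Be} in this setting; see also \cite{Br}. We enlarge $F$ whenever convenient. For a place $v$, let $|\cdot|_v$ extend a standard absolute value on $\Q$, and set $n_v:=[F_v:\Q_v]/[F:\Q]$. Let $H_v^*$ denote real absolute Hodge cohomology if $v\mid\infty$, and continuous $\ell$-adic cohomology over $F_v$, for some $\ell$ with $v\nmid\ell$, otherwise. Then
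\begin{equation}\label{eq:vanish}
H^1_v(\cX,\cH(1))=H^2_v(\cX,\cH(1))=0 .
\end{equation}
For $v\mid\infty$ this holds because the geometric $H^1$ is pure of weight $-1$. For finite $v$ it holds because all Frobenius weights on the geometric $H^1$ are odd.

Hence there is a unique class $\eta_A\in H_v^1(\cX\setminus\{E_A\},\cH(1))$ with residue $\iota_A$, where the residue is summed over $\mathrm{Aut}(E_A)/\pm1$. For $B\in\cO$, set
\[
(A,B)_v:=\tr\big(\iota_B^{-1}\,\eta_A|_{E_B}\big).
\]
Here the Kummer class of $a\in F_v^\times$ is identified with $-\log|a|_v$. For $v\mid p$, Section \ref{sec:finite} shows that $(A,B)_v$ lies in $\Q\log p$ and is independent of $\ell$. The pairing is symmetric, and it depends only on $E_A$, $E_B$, and $\iota_B\iota_A^{-1}$.

If $E_B\cong E_A$, then we first subtract from $\eta_A$ its residue times the Kummer class of a local parameter $t$. As in \cite{GZ2}, we choose $t$ with
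\begin{equation}\label{eq:tangent}
(dt)^6=\Delta\cdot(dq/q)^6
\end{equation}
at the point. By the Kodaira--Spencer isomorphism, the right-hand side generates $(\Omega^1_{\cY/\Z})^{\otimes6}$.

The \emph{height pairing} $\langle A,B\rangle$ is the sum of the linking numbers of disjoint representatives of $Z(A)$ and $Z(B)$, weighted by $n_v$, divided by $24$, and multiplied by Beilinson's sign $(-1)^{2k-1}=-1$.

\begin{lemma}\label{lem:global}
For all $A,B\in\cO$, we have $\langle A,B\rangle=-\sum_vn_v(A,B)_v$. The Hecke operators are self-adjoint for this pairing.
\end{lemma}
\begin{proof}
Choose $Z'$ rationally equivalent to $Z(A)$ and disjoint from $Z(B)$. By averaging, we may assume that $Z'$ lies in the invariant $\varepsilon$-part. The rational equivalence is a motivic cohomology class $g$, defined away from the two supports, with residue $Z(A)-Z'$. By \eqref{eq:vanish}, we have $\eta_A=\eta_{Z'}+\mathrm{reg}_v(g)$.

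Our restriction to a fiber $t=0$ is, up to sign, the map $c\mapsto\mathrm{Res}(\{t\}\cup c)$. It commutes with regulators. Applying it to $g$ and pushing forward along $Z(B)$ gives an element $a\in F^\times\otimes\Q$ which does not depend on $v$. So $24(A,B)_v$ differs from the linking number of $Z'$ and $Z(B)$ by $\log|a|_v$. The product formula gives the first claim.

Uniqueness gives $\eta_{T_nA}=T_n\eta_A$. Hence $(T_nA,B)_v=(A,T_nB)_v$, up to an algebraic change of the local parameters. Such a change does not affect the sum over $v$.
\end{proof}

\subsection{Work of Fay and Brylinski}
For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of determinant $n>0$ and $z=x+iy\in\H$, set
\[
\alpha_g(z):=\tau+is,\qquad\tau:=\frac{a+d}{2\sqrt n},\qquad s:=\frac{b+(a-d)x-c|z|^2}{2y\sqrt n}.
\]
Then $|\alpha_g(z)|=\cosh(d(z,gz)/2)$. For $|\alpha|>1$, define
\begin{equation}\label{eq:Q}
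Q(\alpha):=\frac12\sum_{|\nu|<k}\sum_{m\geq0}\frac{\Gamma(k+\nu+m)\Gamma(k-\nu+m)}{m!\,\Gamma(2k+m)}\alpha^{\nu-k-m}\,\overline\alpha^{\,-\nu-k-m}.
\end{equation}
In the notation of \cite{BJK} for Fay's functions, the $\nu$th term is $-2\pi\widehat{\mathcal Q}^0_{k,\nu}(r)(\alpha/\overline\alpha)^\nu$, where $r^2=1-|\alpha|^{-2}$. Its radial factor equals $-\log r+c_\nu+o(1)$ as $r\to0$, for a constant $c_\nu$. Also $Q(\alpha)\ll|\alpha|^{-2k}$ as $|\alpha|\to\infty$.

By Brylinski \cite{Br}, the archimedean pairing is given by the Green's kernel on the $(0,0)$-part of $\cH$. This bundle is a sum of line bundles of weights $2\nu$ with $|\nu|<k$, and on each of them the kernel is Fay's resolvent \cite{Fa} with spectral parameter $k$. The kernels are computed in \cite{Zh} for $\nu=0$ and in \cite{LS} for $\nu\neq0$. Only the real Hodge structure of $M_E$ enters, so complex multiplication plays no role; see also \cite[Theorem 1.1]{BF}. We record the result.

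\begin{proposition}\label{prop:arch}
Let $v\mid\infty$. If $E_A$ corresponds to $z\in\H$ and $\psi_B\psi_A^{-1}$ corresponds to the matrix $g_0$, then
\[
(A,B)_v=\sum_{g\in\Gamma g_0/\pm1}Q(\alpha_g(z)).
\]
In a term with $gz=z$, the $\nu$th radial factor is replaced by $c_\nu+\log\big(4\pi y|\Delta(z)|^{1/6}\big)$.
\end{proposition}

The last convention reflects \eqref{eq:tangent}, which gives $|t|/r\to4\pi y|\Delta(z)|^{1/6}$. Although the individual resolvents are hypergeometric, their sum has an elementary derivative. Write $\mathcal D:=y^2(\partial_x^2+\partial_y^2)$.

\begin{lemma}\label{lem:ode}
With $\alpha=\tau+is$, we have
\[
\frac{\partial Q}{\partial s}=\frac{\im(\alpha^{1-2k})}{|\alpha|^2-1},\qquad\qquad\mathcal D\big(Q(\alpha_g(z))\big)=-(2k-1)\re\big(\alpha_g(z)^{-2k}\big).
\]
\end{lemma}
\begin{proof}
Apply $\partial_s=i(\partial_\alpha-\partial_{\overline\alpha})$ to \eqref{eq:Q}. For fixed $m$ the sum over $\nu$ telescopes, leaving $\im(\alpha^{1-2k})|\alpha|^{-2m-2}$. Summing over $m$ gives the first identity. As a function of $z$, the quantity $s$ satisfies $\mathcal Ds=2s$ and $y^2|\nabla s|^2=|\alpha|^2-1$. Hence $\mathcal D$ acts on functions of $s$ as $\partial_s(|\alpha|^2-1)\partial_s$, and the second identity follows.
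\end{proof}

\section{Local pairings at the finite places}\label{sec:finite}

Let $v\mid p$. We extend $F_v$ so that all curves involved have good or split multiplicative reduction. Let $K$ be the completed maximal unramified extension of $F_v$, with ring of integers $R$ and uniformizer $\pi$. We may assume that $A=[E]$.

First suppose that $E$ has good reduction $\overline E$. Let $R[[t]]$ be the universal deformation ring of $\overline E$, with $E$ at $t=0$. A curve $E'$ over $R$ together with an isomorphism $\varphi:\overline{E'}\to\overline E$ has a coordinate $t(E',\varphi)$.

\begin{lemma}\label{lem:good}
In the case of good reduction, we have
\[
(A,B)_v=-\sum_\varphi\chi(\varphi\overline\psi_B)\log|t(E_B,\varphi)|_v.
\]
The sum runs over the isomorphisms $\varphi:\overline E_B\to\overline E$ modulo $\pm1$ for which $t(E_B,\varphi)\neq0$.
\end{lemma}
\begin{proof}
The sheaf $\cH$ is lisse on $\cY$ over the integers of $F_v$. The geometric cohomology of $(\cY,\cH(1))$ lies in degree one and is unramified, with Frobenius weights $-1$ and $2k-2$. So the absolute cohomology of $(\cY,\cH(1))$ vanishes, both over $F_v$ and over its integers. It follows that $\eta_A$ extends to the complement of the closure of $E_A$ in the integral model.

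On the strict henselization at $\overline E_B$, the sheaf is constant. The class is therefore the sum, over the branches of this closure, of the residue times the Kummer class of a local equation. The branches are indexed by $\varphi$, and evaluating at $E_B$ gives the formula. A branch through $E_B$ contributes zero, because the parameter in \eqref{eq:tangent} agrees with $t$ to first order up to a unit.
\end{proof}

Now suppose that $E_A$ and $E_B$ are Tate curves with parameters $q_A$ and $q_B$. Put $s_A:=-\log|q_A|_v$ and $s_B:=-\log|q_B|_v$.

\begin{lemma}\label{lem:tate}
If $q_A\neq q_B$, then
\[
(A,B)_v=\min(s_A,s_B)^k\max(s_A,s_B)^{1-k}-\delta_{s_A=s_B}(2k-1)\log\left|1-\frac{q_A}{q_B}\right|_v .
\]
Moreover, $(A,A)_v=\left(1-\frac{2k-1}6\right)s_A$.
\end{lemma}
\begin{proof}
By symmetry we may assume that $s_B\leq s_A$. We rescale so that $s_A=\ord(q_A)$ and $s_B=\ord(q_B)$, and we trivialize $\Z_\ell(1)$. Pull $\eta_A$ back along the Tate curve with parameter $u$ to the spectrum of $R[[u]][1/\pi u(u-q_A)]$. Let $\mathrm k_\phi$ denote the Kummer character of a unit $\phi$. Both $\cM$ and $M_E$ have stalk $V:=\Sym^\kappa\Q_\ell^2$, with monodromy $\exp(\mathrm k_uN)$ and $\exp(\mathrm k_{q_A}N)$ respectively, where $N$ is regular nilpotent. Thus $\cH=\End(V)$, and we may take $\iota_A=1$.

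The isogeny $\psi_B$ is induced by the $a$th power map on $\mathbb G_m$, where $q_A^a=q_B^b$. It has degree $ab$. So $\iota_B$ preserves $NV$ and acts on $V/NV$ by
\begin{equation}\label{eq:scalar}
(b/a)^{k-1}=(s_A/s_B)^{k-1}.
\end{equation}
If $s_A=s_B$, then $\iota_B$ is unipotent.

Let $\gamma$ and $\sigma$ generate the $\ell$-inertia along $u=0$ and $\pi=0$. The class $\eta_A$ is trivial on $\gamma$, because it extends over the cusp. It is also trivial on $\sigma$. Indeed, its restriction to the inertia group of the special fiber of $\cY$ lies in $\cH/(\sigma-1)\cH\cong\cM$ and is invariant under the geometric monodromy of that fiber. By Igusa's theorem, $\cM$ has no such invariants.

We remove the residue at $q_A$ with the polylogarithm class \cite{BD}. The subsheaf $\Q_\ell[N]\subset\cH$ is the pullback under $\xi:=q_A/u$ of a unipotent sheaf on $\mathbb G_{m,R}$. Let $\mathcal L$ be its extension by zero to $\mathbb A^1_R$. By d\'evissage to the constant sheaf, $H^*(\mathbb A^1_R,\mathcal L)=0$. So there is a class $\mathrm{pol}\in H^1(\mathbb A^1_R\setminus\{1\},\mathcal L)$ with residue $1$. It has the following properties.
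\begin{enumerate}
\item It vanishes on every strictly henselian local scheme over $\mathbb A^1_R\setminus\{1\}$. Hence it is trivial on $\sigma$, and it is trivial at $u=q_B$ unless $q_A/q_B\equiv1\pmod\pi$.
\item On the strict henselization at $\xi=1$, $\pi=0$, it equals its residue times $\mathrm k_{1-\xi}$. Together with (1), this shows that it contributes $\delta_{s_A=s_B}(2k-1)\ord(1-q_A/q_B)$ to $(A,B)_v$.
\item Modulo $N$ it equals $\mathrm k_{1-\xi}$, which takes the value $-1$ on $\gamma$.
\end{enumerate}

The difference $\eta_A-\mathrm{pol}$ extends across $u=q_A$. By Abhyankar's lemma, it is given by a cocycle $c$ on the abelian group $\Z_\ell\gamma\times\Z_\ell\sigma$. By the above we may arrange that $c(\sigma)=0$, and we have $c(\gamma)\equiv1\pmod{N\End(V)}$. The relation $\gamma\sigma=\sigma\gamma$ then gives $c(\gamma)N=0$.

At the point $u=q_B$, inertia is generated by $\gamma^{s_B}\sigma$. The endomorphism $c(\gamma^{s_B}\sigma)$ annihilates $NV$ and acts on $V/NV$ by $s_B$. By \eqref{eq:scalar},
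\[
\tr\big(\iota_B^{-1}c(\gamma^{s_B}\sigma)\big)=s_B^ks_A^{1-k}.
\]
This proves the first formula. For $B=A$, the same computation gives the value $s_A$ with respect to the parameter $1-\xi$. Passing to the parameter \eqref{eq:tangent} adds $(2k-1)\log|\Delta(q_A)|_v^{1/6}$.
\end{proof}

\section{Hecke correspondences and the proof of Theorem \ref{thm:formula}}\label{sec:formula}

The \emph{potential} of a measure $\mu$ on $\Gamma\backslash\H$ is $U_\mu(a):=\int\log|a-j(w)|\,d\mu(w)$. We write $|\mu|$ for the total mass. By Gauss's lemma,
\begin{equation}\label{eq:mahler}
m(\mu,a)=\sum_{v\mid\infty}n_vU_\mu(a_v)+|\mu|\sum_{v\nmid\infty}n_v\log^+|a|_v ,
\end{equation}
where $a_v\in\C$ is the image of $a$ at $v$. All our measures are invariant under $w\mapsto-\overline w$, so the choice between two conjugate embeddings does not matter. Set $U_{f,v}(a):=U_{\mu_f}(a_v)$ for $v\mid\infty$, and $U_{f,v}(a):=\log^+|a|_v$ otherwise.

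Fix $n\geq1$. Let $\delta:=1$ if $n$ is a square and $\delta:=0$ otherwise. Define the following rational function with rational exponents:
\[
R_n(X):=n^{(k-\frac12)\delta}\prod_{E'}\ \prod_{\substack{\psi\in\End(E')\setminus\Z\\\deg\psi=n}}\big(X-j(E')\big)^{\chi(\psi)/|\mathrm{Aut}(E')|}.
\]
In this notation, the Eichler--Selberg trace formula \cite{Za} reads
\begin{equation}\label{eq:ES}
2\sum_f\lambda_f(T_n)+\deg R_n+n^{1-k}\sum_{ad=n}\min(a,d)^{2k-1}=\delta\,\frac{2k-1}6 .
\end{equation}

\begin{proposition}\label{prop:local}
Let $E$ be an elliptic curve over $F_v$ with no endomorphism of degree $n$ outside $\Z$. With $A=[E]$ and $j=j(E)$, we have
\[
(A,T_nA)_v=-\log|R_n(j)|_v-2\sum_f\lambda_f(T_n)U_{f,v}(j).
\]
\end{proposition}
\begin{proof}
\emph{Multiplicative reduction.} The curves in $T_nA$ have parameters $\zeta q_A^{a/d}$, with $ad=n$ and $\zeta^d=1$. Lemma \ref{lem:tate} and the identity $\prod_{\zeta\neq1}(1-\zeta)=d$ give
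\[
(A,T_nA)_v=\left(n^{1-k}\sum_{ad=n}\min(a,d)^{2k-1}-\delta\,\frac{2k-1}6\right)s_A-\delta(2k-1)\log|\sqrt n|_v .
\]
Singular moduli are integral, so $\log|j-j(E')|_v=s_A=U_{f,v}(j)$ for each factor of $R_n$. The claim is now \eqref{eq:ES}.

\emph{Good reduction.} Here $U_{f,v}(j)=0$. Let $\psi\in\End(\overline E)$ have degree $n$. The locus where $\psi$ lifts to an isogeny between two deformations is cut out by one equation $h_\psi(t,t')$. It is finite and flat over $R[[t]]$ and \'etale in characteristic zero \cite[Chapter 6]{KM}. Thus $h_\psi(0,t')$ is a unit times $\prod(t'-t(E_B,\varphi))$, where the product is over $B\in T_nA$ and $\varphi$ with $\varphi\overline\psi_B=\psi$. We group the terms of Lemma \ref{lem:good} according to $\pm\psi$.

If $\psi=\sqrt n\in\Z$, then one root is $t'=0$ and is omitted. To first order, the obstruction to lifting $\psi$ is $\sqrt n(t-t')$. So the other roots contribute $-(2k-1)\log|\sqrt n|_v$.

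If $\psi\notin\Z$, then the contribution is $-\chi(\psi)\log|h_\psi(0,0)|_v$. The series $h_\psi(t,t)$ is nonzero modulo $\pi$, since a generic elliptic curve in characteristic $p$ has endomorphism ring $\Z$. Its roots are simple, and they are the lifts of the pair $(\overline E,\psi)$ to characteristic zero. We regroup by these lifts $(E',\psi')$ and use \cite[Proposition 2.3]{GZ1}, which states that
\[
\sum_{\varphi\bmod\pm1}\log|t(E',\varphi)|_v=\log|j-j(E')|_v .
\]
The total is $-\log|R_n(j)|_v$.

\emph{Archimedean places.} Let $G(z)$ be the value of $(A,T_nA)_v$ at $z\in\H$, and let $M_n$ be the set of integral matrices of determinant $n$ modulo $\pm1$. By Proposition \ref{prop:arch},
\[
G(z)=\sum_{\substack{g\in M_n\\g\text{ not scalar}}}Q(\alpha_g(z))+\delta\Bigg(\sum_{|\nu|<k}c_\nu+(2k-1)\log\big(4\pi y|\Delta(z)|^{1/6}\big)\Bigg).
\]
We must show that $H:=G+\log|R_n(j)|+2\sum_f\lambda_f(T_n)U_{\mu_f}(j)$ vanishes. Lemma \ref{lem:ode} and Petersson's kernel for $T_n$ \cite{Za} give
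\[
\mathcal DG=-(2k-1)\re\sum_{g\in M_n}\alpha_g(z)^{-2k}=-4\pi\sum_f\lambda_f(T_n)\frac{y^{2k}|f(z)|^2}{\|f\|^2}.
\]
Since $\mathcal DU_{\mu_f}(j(z))=2\pi y^{2k}|f(z)|^2/\|f\|^2$, the function $H$ is harmonic outside finitely many points of the $j$-line. Suppose that $g$ fixes $z_0$ and corresponds to the endomorphism $\psi$. Then Lemma \ref{lem:ode} gives $Q(\alpha_g(z))=-\chi(\psi)\log|z-z_0|+O(1)$. These singularities cancel those of $\log|R_n(j)|$. So $H$ is harmonic on all of $\C$.

It remains to let $y\to\infty$. The terms with $c\neq0$ contribute $O(y^{2-2k})$. For $c=0$ and $a\neq d$ we have $\tau>1$, so $Q$ is smooth in $s$. By Poisson summation, the sum over $b$ is then a constant times $y$, up to $o(1)$.

For $a=d=\sqrt n$ we have $\tau=1$ and $s=b/(2y\sqrt n)$. Write
\[
Q(1+is)=\left(k-\tfrac12\right)\log\left(1+s^{-2}\right)+Q_1(s).
\]
By Lemma \ref{lem:ode}, $Q_1'$ is a rational function with no real poles, and it is $O(s^{-3})$ at infinity. Moreover $Q_1(0)=\sum c_\nu$. So the scalar term completes the sum of $Q_1$ to a sum over all $b\in\Z$, which is again a constant times $y$, up to $o(1)$. The product formula for $\sinh$ gives
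\[
\sum_{b\neq0}\log\left(1+\frac{4ny^2}{b^2}\right)=4\pi y\sqrt n-2\log\left(4\pi y\sqrt n\right)+o(1).
\]
Altogether $G(z)=C_1y-\delta(2k-1)\log\sqrt n+o(1)$ for some constant $C_1$. Since $U_{\mu_f}(j(z))=2\pi y+o(1)$, we obtain $H=C_2\log|j|+o(1)$. A harmonic function on $\C$ with this behavior is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
We may take $T=T_n$. If $E$ has no endomorphism of degree $n$ outside $\Z$, then we sum Proposition \ref{prop:local} over $v$. The product formula removes $R_n(j)$. Lemma \ref{lem:global} and \eqref{eq:mahler} give the claim.

Otherwise $E$ has CM, so it has no places of multiplicative reduction. Let $A'$ tend $v$-adically to $A=[E]$. Each endomorphism $\pm\psi\notin\Z$ of degree $n$ gives a point $B'\in T_nA'$ with $t(B')=c_\psi t(A')+O(t(A')^2)$. Here $c_\psi=(\psi/\overline\psi)^{\pm1}$ is an algebraic number different from $1$ and independent of $v$. By Proposition \ref{prop:arch} and Lemma \ref{lem:good},
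\[
(A',T_nA')_v=(A,T_nA)_v-\sum_{\pm\psi}\chi(\psi)\log|(1-c_\psi)t(A')|_v+o(1).
\]
So Proposition \ref{prop:local} holds at $A$, with $R_n(j)$ replaced by the value at $A$ of $R_n(j)\prod_{\pm\psi}((1-c_\psi)t)^{-\chi(\psi)}$. This is an element of $\overline\Q^\times\otimes\Q$ which does not depend on $v$, and we conclude as before.
\end{proof}

\section{Isogeny classes and their mass measures}\label{sec:class}

\subsection{A trace identity}
The set $\cO$ is the restricted product over all primes $\ell$ of rooted $(\ell+1)$-regular trees, and $T_\ell$ is the adjacency operator of the $\ell$th tree. Let $\sigma_{\ell^0}$ be the line spanned by the root. For $i\geq1$, let $\sigma_{\ell^i}$ be the space of functions on the vertices of depth $i$ which sum to zero over the children of each vertex of depth $i-1$. Put $\sigma_n:=\bigotimes_{\ell^i\|n}\sigma_{\ell^i}\subset\R[\cO]$. Let $\mathcal B_n$ be an orthonormal basis of $\sigma_n$ for the counting inner product.

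\begin{lemma}\label{lem:tree}
There are $P_{n,d}\in\T$, each a product of factors depending only on the $\ell$-parts of $n$ and $d$, such that in $\R[\cO]\otimes_\T\R[\cO]$ we have
\[
\sum_{\phi\in\mathcal B_n}\phi\otimes\phi=\sum_{d\mid n}P_{n,d}\sum_{\substack{C\in\cO\\|C|=d}}C\otimes C .
\]
\end{lemma}
\begin{proof}
It suffices to treat $n=\ell^i$ with $i\geq1$. Let $u^-$ be the parent of a vertex $u$, with $u^-:=0$ for the root. Let $S_i$, $X_i$, and $X_i'$ be the sums of $u\otimes u$, $u\otimes u^-$, and $u^-\otimes u$ over the vertices of depth $i$. Then $X_i+X'_{i-1}=X_i'+X_{i-1}=T_\ell S_{i-1}$. By induction, $X_i$ and $X_i'$ are $\R[T_\ell]$-combinations of $S_0,\dots,S_{i-1}$. The left-hand side of the lemma equals
\[
S_i-\frac1c\sum_{\operatorname{depth}u=i-1}(T_\ell u-u^-)\otimes(T_\ell u-u^-),
\]
where $c$ is the number of children of $u$. Expanding gives the claim.
\end{proof}

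We may also label the vertices by primitive matrices $g_C=\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$, with $b$ taken modulo $d$. Set $f_C(z):=(a/d)^kf(g_Cz)$, and extend this linearly to $f_\phi$ for $\phi\in\R[\cO]$. Then $f_{T\phi}=\lambda_f(T)f_\phi$. Define the positive measure
\[
d\mu_{f,n}:=\frac{y^{2k}}{\|f\|^2}\sum_{\phi\in\mathcal B_n}|f_\phi(z)|^2\,\frac{dx\,dy}{y^2},
\]
so that $\mu_{f,1}=\mu_f$. Let $T_d'$ be the correspondence of cyclic isogenies of degree $d$. Applying Lemma \ref{lem:tree} to $\phi\otimes\phi'\mapsto f_\phi\overline{f_{\phi'}}$ gives
\begin{equation}\label{eq:mufn}
\mu_{f,n}=\sum_{d\mid n}\lambda_f(P_{n,d})\,T_d'\mu_f .
\end{equation}
In particular, $\mu_{f,n}$ is a measure on $\Gamma\backslash\H$.

\begin{proposition}\label{prop:trace}
For every $E$ over $\overline\Q$, every $n\geq 1$, and every $T\in\T$, we have
\[
\sum_{\phi\in\mathcal B_n}\langle\phi,T\phi\rangle=2\sum_f\lambda_f(T)\,m\big(\mu_{f,n},j(E)\big).
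\]
\end{proposition}
\begin{proof}
Use Lemmas \ref{lem:global} and \ref{lem:tree}, and apply Theorem \ref{thm:formula} to each $E/C$. The left-hand side becomes
\[
2\sum_f\lambda_f(T)\sum_{d\mid n}\lambda_f(P_{n,d})\sum_{|C|=d}m\big(\mu_f,j(E/C)\big).
\]
The innermost sum equals $m(T_d'\mu_f,j(E))$, as one checks place by place in \eqref{eq:mahler}. At infinite places this holds because the modular polynomial is symmetric and monic, up to sign. At finite places it follows from Tate's parametrization. Now apply \eqref{eq:mufn}.
\end{proof}

\subsection{Fourier coefficients}
Fix $f$ and $n$. Write
\[
f_\phi(z)=\sum_{r\in\frac1n\Z,\ r>0}c_\phi(r)r^{k-\frac12}e^{2\pi irz},\qquad\omega(r):=\sum_{\phi\in\mathcal B_n}|c_\phi(r)|^2 .
\]
We need a Chebyshev-type inequality, as used by Hall and by Halberstam and Richert \cite{HR}, with constants independent of $f$ and $n$. Set $\Psi(t):=0$ for $t<2$, and $\Psi(t):=8.7t-11$ for $t\geq2$.

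\begin{lemma}\label{lem:hall}
We have $\omega(1/n)=1$. For every $X>0$,
\[
\sum_{r\leq X}\omega(r)\log^+r\leq\sum_r\omega(r)\Psi(X/r).
\]
\end{lemma}
\begin{proof}
Put $\tilde a(N):=N^{1/2-k}a_f(N)$. The coefficient $c_C(r)$ of $f_C$ is $(a/d)^{1/2}\tilde a(rd/a)e^{2\pi irb/a}$. Thus $\sum_{|C|=d}|c_C(r)|^2$ factors over the primes. By Lemma \ref{lem:tree}, we get $\omega(r)=\prod_\ell\omega_\ell(\ord_\ell r)$. If $\ell^i\|n$, then $\omega_\ell(\nu)$ is the value of $\omega(\ell^\nu)$ for $n=\ell^i$. Define
\[
\beta(\ell):=4,\quad\beta(\ell^2):=\ell+1,\quad\beta(\ell^3):=8(\ell-1),\quad\beta(\ell^e):=\tfrac32(e-1)\ell^{e/2}\quad(e\geq4).
\]
We first prove that
\begin{equation}\label{eq:localhall}
\nu\,\omega_\ell(\nu)\leq\sum_{e\geq1}\beta(\ell^e)\,\omega_\ell(\nu-e)\qquad(\nu\geq1).
\end{equation}
By Deligne's bound, there is a real $\theta$ such that $u_m:=\tilde a(\ell^m)=\sin((m+1)\theta)/\sin\theta$ for $m\geq-1$.

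\emph{The case $i=0$.} Here
\[
\sum_\nu\omega_\ell(\nu)Y^\nu=\frac{1+Y}{(1-Y)(1-2Y\cos2\theta+Y^2)}.
\]
Taking the logarithmic derivative gives \eqref{eq:localhall} as an equality, with $\beta(\ell^e)$ replaced by $1-(-1)^e+2\cos(2e\theta)$. This number is at most $\beta(\ell^e)$.

\emph{The case $i\geq1$.} We show that $\omega_\ell(-i)=1$, and that $\nu\omega_\ell(\nu)\leq\beta(\ell^e)$ for $\nu\geq1$ and $e:=\nu+i$. Each vertex of depth $i-1$ contributes to $\omega(r)$ the sum of the squared deviations of the coefficients of its children from their mean.

Call $a/d$ the level of a vertex. The forms $f(\ell^hz)$ make up a ray starting at the root. A vertex of level $\Lambda$ off this ray has $\ell$ children of level $\Lambda/\ell$. By orthogonality of characters, it contributes $\Lambda$ at $r=\Lambda/\ell$ and nothing at other powers of $\ell$. The vertices of depth $i-1$ which leave the ray after $h\leq i-2$ steps have level $\ell^{2h-i+1}$. There are $\ell^{i-1}$ of them if $h=0$, and $(\ell-1)\ell^{i-2-h}$ otherwise. So together they contribute $1$, respectively $(\ell-1)\ell^{h-1}$, at $\nu=2h-i$.

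The vertex on the ray contributes only for $\nu\geq i-2$. At $\nu=i-2$ it contributes $1$ if $i=1$, and at most $(\ell-1)\ell^{i-2}$ otherwise. Hence $\omega_\ell(-i)=1$, and $\omega_\ell(\nu)\leq\ell^{e/2}$ for $\nu\leq i-2$. This suffices, since $1\leq\nu\leq i-2$ forces $e\geq4$.

Now let $m:=\nu-i\geq-1$. One child of the vertex on the ray has coefficient $\ell^{i/2}u_m$. The others, at most $\ell$ in number, all have coefficient $\ell^{i/2-1}u_{m+2}$. Therefore
\[
\omega_\ell(\nu)\leq\frac{\ell^{i-1}}{\ell+1}(\ell u_m-u_{m+2})^2 .
\]
For $m=-1$ the square is at most $4$. For $m\geq0$ we claim that it is at most $(\ell-1)^2(m+1)^2+4\ell$. By symmetry and continuity we may assume that $0<\theta\leq\pi/2$. Then
\[
(\ell u_m-u_{m+2})^2=\left(\frac{(\ell-1)^2}{\sin^2\theta}+4\ell\right)\sin^2\big((m+1)\theta-\theta'\big),\qquad\tan\theta'=\frac{\sin2\theta}{\ell-\cos2\theta}.
\]
Since $0\leq\theta'\leq2\theta$, the last sine is at most $(m+1)\sin\theta$ in absolute value. This proves the claim.

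For $e=2$ and $e=3$ we obtain $\nu\omega_\ell(\nu)\leq\ell+1$ and $\nu\omega_\ell(\nu)\leq8(\ell-1)$. For $e\geq4$ we obtain $\omega_\ell(\nu)\leq\frac32\ell^{e/2}$, using for $m\geq0$ the elementary inequality
\[
(\ell-1)^2(m+1)^2+4\ell\leq\tfrac32(\ell+1)\ell^{1+m/2}.
\]
It is checked directly for $m\leq5$ and follows by induction for larger $m$. This proves \eqref{eq:localhall}.

Since $\log^+r\leq\sum_\ell\max(\ord_\ell r,0)\log\ell$, the lemma holds with $\Psi$ replaced by $\Psi_0(t):=\sum_{\ell^e\leq t}\beta(\ell^e)\log\ell$. It remains to show that $\Psi_0\leq\Psi$.

We have $\sum_{\ell\leq t}\log\ell<1.002t$ by \cite{RS}. So the terms with $e\leq2$ contribute at most $5.01t+1.002\sqrt t$. For a fixed prime, induction on $e$ shows that the terms with $e\geq3$ contribute at most
\[
1.3t\quad(\ell=2),\qquad0.77t\quad(\ell=3),\qquad\frac{8(\ell-1)\log\ell}{\ell^3}\,t\quad(\ell\geq5).
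\]
The last bounds sum to less than $1.4t$, and these terms are absent if $t<125$. Thus $\Psi_0(t)\leq8.48t+1.002\sqrt t$ for all $t$, and $\Psi_0(t)\leq7.08t+1.002\sqrt t$ for $t<125$. This gives $\Psi_0(t)\leq\Psi(t)$ for $t\geq9$. Finally, $\Psi_0$ is less than $3$, $10$, and $30$ on the intervals $[2,3)$, $[3,5)$, and $[5,9)$ respectively.
\end{proof}

\section{Positivity of potentials and the proofs of Theorems \ref{thm:positive} and \ref{thm:class}}\label{sec:positive}

Let $\mathcal F$ be the standard fundamental domain. The main result of this section shows that no term in \eqref{eq:mahler} is negative.

\begin{theorem}\label{thm:potential}
For every weight, every eigenform $f$, every $n\geq1$, and every $z=x+iy\in\mathcal F$, we have
\[
U_{\mu_{f,n}}(j(z))\geq\frac y{15}\,|\mu_{f,n}|>0.
\]
\end{theorem}

The idea is as follows. Mass which concentrates near $z$ can lower the potential by a multiple of $\log k$. By Lemma \ref{lem:hall}, any such mass forces further mass toward the cusp, where $\log|j|$ is large. The gain exceeds the loss.

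Set $L(s):=-\log(1-e^{-|s|})$. For $w\in\mathcal F$, write $y_w:=\im(w)$. Let $w_1=w,w_2,\dots$ be the points $\gamma w$, for $\gamma\in\Gamma_\infty\backslash\Gamma$, whose imaginary parts $y_i$ exceed $1/2$. A coset other than the first must have $|c|=1$ and $|\re(w)\pm d|<1$. So there are at most three such points, and $y_i\leq1$ for $i\geq2$.

\begin{lemma}\label{lem:pointwise}
For $z,w\in\mathcal F$, we have
\[
\log|j(z)-j(w)|\geq2\pi\max(y,y_w)-0.92-\sum_iL\big(2\pi(y_i-y)\big).
\]
\end{lemma}
\begin{proof}
Consider $\Phi(q):=q\,(j(q)-j(w))$ on the disc $|q|\leq e^{-\pi}$. We have $\Phi(0)=1$, and the zeros inside the disc are $q_i:=e^{2\pi iw_i}$. Let $m_0$ and $m_1$ be the mean and the maximum of $\log|\Phi|$ on the boundary. The point $q_z:=e^{2\pi iz}$ satisfies $e^\pi|q_z|<0.1003$, so its Poisson kernel is at most $1.223$. The Poisson--Jensen formula therefore gives
\begin{equation}\label{eq:PJ}
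\log|j(z)-j(w)|\geq2\pi y-0.223(m_1-m_0)+\sum_i\left(\log\left|1-\frac{q_z}{q_i}\right|-\log\left|1-e^{2\pi}\overline{q_i}q_z\right|\right).
\end{equation}

By Jensen's formula, $m_0=2\pi\sum_i(y_i-\frac12)\geq2\pi(y_w-\frac12)$. We also have $m_0\geq2\pi$. To see this, assume that $0\leq\re(w)\leq\frac12$. For fixed $y_w\geq\sqrt3/2$, the function $y_w(1+|w|^{-2}+|w-1|^{-2})$ is smallest at $\re(w)=0$. There it equals $u+1/u$ with $u=y_w+1/y_w\geq2$. So three translates of $w$ have imaginary parts with sum at least $5/2$.

The Fourier coefficients of $j$ are positive. Hence $|j|\leq j(i/2)=287496$ on the boundary circle, and
\begin{equation}\label{eq:jbound}
|j(w)|\leq e^{2\pi y_w}+2079\qquad(w\in\mathcal F).
\end{equation}
It follows that
\[
m_1-m_0\leq\log\left(289575+e^{2\pi y_w}\right)-\max(3\pi,2\pi y_w)<3.2.
\]
The terms $\log|1-e^{2\pi}\overline{q_i}q_z|$ sum to at most $0.1003^2+2\log1.1003<0.202$. Finally,
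\[
\log|1-q_z/q_i|\geq2\pi\max(y_i-y,0)-L(2\pi(y_i-y)).
\]
Inserting these bounds into \eqref{eq:PJ} gives the claim.
\end{proof}

Let $G$ be a random variable with the gamma density $t^{2k-2}e^{-t}/(2k-2)!$, and put $V_r:=G/(4\pi r)$. Unfolding and Parseval's identity give a constant $C>0$ such that, for all measurable $\Theta\geq0$,
\begin{equation}\label{eq:unfold}
\int_{\mathcal F}\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Theta(\im\gamma w)\,d\mu_{f,n}(w)=C\sum_r\omega(r)\,\mathbf E[\Theta(V_r)].
\end{equation}

\begin{lemma}\label{lem:gamma}
For $y\geq\sqrt3/2$ and $r>0$, we have
\[
\mathbf E\left[\delta_{V_r>1/2}\,L\big(2\pi(V_r-y)\big)\right]\leq1.47\,\mathbf P\left(V_r>\tfrac12\right)+\tfrac12\log^+(r)\,\mathbf P(V_r\geq0.7).
\]
\end{lemma}
\begin{proof}
Put $s_0:=2\pi(y-0.7)>1.04$. If $V_r<0.7$, then $L\leq L(1.04)<1.47$. So it suffices to bound the expectation of $L$, conditioned on $V_r\geq0.7$, by $1.47+\frac12\log^+r$. Since $L(s)\leq-\log s+s/2$ for $s>0$, the decreasing function $\overline L(a):=\frac1a\int_0^aL(s)\,ds$ satisfies
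\[
\overline L(a)\leq1-\log a+a/4.
\]

First suppose that the mode $(2k-2)/(4\pi r)$ of $V_r$ is at most $0.7$. The conditional density is then decreasing, so it is a mixture of uniform densities on intervals $[0.7,b]$. If $b\leq y$, then the mean of $L$ on such an interval is at most $\overline L(s_0)<1.221$. If $b>y$, then in the variable $s$ the integral of $L-1.47$ over the interval is at most
\[
s_0\big(\overline L(s_0)-1.47\big)+\int_0^\infty\max(L(s)-1.47,0)\,ds<-0.258+0.248<0 .
\]

Now suppose that the mode exceeds $0.7$. The median of a gamma distribution exceeds its mode, so $\mathbf P(V_r\geq0.7)\geq\frac12$. By Stirling's inequality, the density of $V_r$ is at most $4\pi r/\sqrt{2\pi(2k-2)}<1.7\sqrt r$. The conditional density of $2\pi(V_r-y)$ is therefore at most $1/(2a)$, where $a:=0.92/\sqrt{\max(r,1)}$. As $L$ decreases in $|s|$, the conditional expectation is at most $\overline L(a)<1.32+\frac12\log^+r$.
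\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:potential}]
Write $\mu:=\mu_{f,n}$. Its mass is positive because $\omega(1/n)=1$. Apply Lemma \ref{lem:hall} with $X=G/(2.8\pi)$ and take expectations. This gives
\[
\sum_r\omega(r)\log^+(r)\,\mathbf P(V_r\geq0.7)\leq\sum_r\omega(r)\,\mathbf E[\Psi(V_r/0.7)].
\]
We combine this with Lemma \ref{lem:gamma} and use \eqref{eq:unfold} twice. There are at most three points $w_i$, and $\Psi(y_i/0.7)=0$ for $i\geq2$. Hence
\[
\int_{\mathcal F}\sum_iL\big(2\pi(y_i-y)\big)\,d\mu(w)\leq\int_{\mathcal F}\left(4.41+\tfrac12\Psi(y_w/0.7)\right)d\mu(w).
\]
With $Y:=\max(y,y_w)$, Lemma \ref{lem:pointwise} now yields
\[
U_\mu(j(z))\geq\int_{\mathcal F}\left(2\pi Y-5.33-\tfrac12\Psi(y_w/0.7)\right)d\mu(w).
\]
If $y_w<1.4$, then the $\Psi$-term vanishes and $5.33<6.16Y$. If $y_w\geq1.4$, then $5.33+\frac12\Psi(y_w/0.7)<6.215y_w$. In both cases the integrand exceeds $(2\pi-6.215)Y>y/15$.
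\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
By \eqref{eq:jbound}, we have $\log^+|j(z)|\leq9y$ on $\mathcal F$. Hence $y/15\geq(1+\log^+|j(z)|)/160$. Theorem \ref{thm:potential} and \eqref{eq:mahler} give
\begin{equation}\label{eq:lower}
m(\mu_{f,n},a)\geq\frac{1+h(a)}{160}\,|\mu_{f,n}|>0\qquad(a\in\overline\Q).
\end{equation}
Now take $n=1$, use that $T$ is self-adjoint, and apply Theorem \ref{thm:formula} to $T^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
(1) Let $\mathcal K:=\prod_{\ell\in S}\mathrm{PGL}_2(\Z_\ell)$, and let $n$ run over the products of primes in $S$. The group $\mathrm{PGL}_2(\Z_\ell)$ has $i+1$ orbits on pairs of vertices of depth $i$. Its representation on the functions on these vertices is $\sigma_{\ell^0}\oplus\dots\oplus\sigma_{\ell^i}$. So the $\sigma_n$ are absolutely irreducible and pairwise inequivalent representations of $\mathcal K$. Moreover, induction on the depth shows that $\R[\cO_S]=\sum_n\T_S\sigma_n$.

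The height pairing is Galois invariant, hence $\mathcal K$-invariant, and $\mathcal K$ commutes with $\T_S$. By Schur's lemma, the spaces $\T_S\sigma_n$ are mutually orthogonal. For $\phi,\phi'\in\sigma_n$ with counting inner product $\phi\cdot\phi'$, Schur's lemma and Proposition \ref{prop:trace} give
\[
\langle T\phi,T'\phi'\rangle=\frac{2\,\phi\cdot\phi'}{\dim\sigma_n}\sum_f\lambda_f(T)\lambda_f(T')\,m\big(\mu_{f,n},j(E)\big).
\]
Thus $I_S\R[\cO_S]$ lies in the radical. By \eqref{eq:lower}, the pullback of the pairing under the surjection
\[
\bigoplus_n(\T_S/I_S)\otimes\sigma_n\longrightarrow\R[\cO_S]/I_S\R[\cO_S]
\]
is positive definite. This map is therefore an isomorphism, and (1) follows.

(2) By strong multiplicity one, $\T_S/I_S$ has dimension $\dim S_{2k}(\Gamma)$. For $d\mid n$, the space $\T_S\sigma_d$ is spanned by rational combinations of subgroups, each of which is fixed by $\mathrm{Gal}(\overline F/F(E[n]))$. We have $\sum_{d\mid n}\dim\sigma_d=n\prod_{\ell\mid n}(1+1/\ell)$. Since the height pairing factors through the Chow group, the claim follows from (1).
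\end{proof}

\end{document}
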